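\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}
\title[The sharp Steklov bound in higher dimensions]
{The sharp bound for the first Steklov eigenvalue in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$ we find the supremum of the first nonzero Steklov eigenvalue over domains in $\R^n$ of given boundary volume, answering a question of Fraser and Schoen. The supremum is not attained. It is approached by balls with a finely perforated core, and also by domains diffeomorphic to a ball. More generally, we find the sharp bound when both the volume and the boundary volume are prescribed. It has a closed form when $n\geq 7$, and is determined by one trajectory of a damped pendulum when $3\leq n\leq 6$.
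\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how large the first nonzero Steklov eigenvalue $\sigma_1(\Omega)$ of a domain $\Omega\subset\R^n$, $n\geq3$, can be when its boundary volume is given. That is, we compute
\[
  \sigma^*(n)=\sup\{\sigma_1(\Omega)|\partial\Omega|^{\frac1{n-1}}:\ \Omega\subset\R^n\}.
\]
By a domain we mean a bounded connected open set with Lipschitz boundary. We write $\B_r$ for the ball of radius $r$ about the origin, and $\B=\B_1$.

If the volume is fixed instead, the ball is the maximizer by a theorem of F. Brock \cite{Br}. For fixed boundary volume the ball is the maximizer among simply connected plane domains (R. Weinstock \cite{W}) and among convex domains in any dimension \cite{BFNT}. Convexity has since been relaxed to star-shapedness with mean convexity \cite{KW}, and to the outward minimizing property \cite{GWZ}. On the other hand, A. Fraser and R. Schoen \cite{FS} showed that for $n\geq 3$ the ball is not a maximizer even among contractible domains. They gave an explicit upper bound for $\sigma^*(n)$ and left open the question of its value; see also \cite[Open Problem 2]{GP}. In the plane $\sigma^*(2)=8\pi$, by work of Kokarev \cite{Ko} and of Girouard, Karpukhin and Lagac\'e \cite{GKL}. For $n\geq3$ the closest result is due to D. Vinokurov \cite{V}. He found the supremum of a different quantity, $\sigma_1(\Omega)|\partial\Omega||\Omega|^{\frac{2-n}{n}}$, when $n\geq 7$, and he notes that $\sigma^*(n)$ was not known for any $n\geq3$.

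Our answer is expressed by a continuous, concave, strictly decreasing function $\Lambda_n$ on $[0,1]$ with $\Lambda_n(1)=1$. For $n\geq7$ it is
\begin{equation}\label{eq:closed}
  \Lambda_n(\sigma)=\sigma+\frac{n-1}{n-2}
  \left(\frac{(n-1)(1-\sigma)}{n-1+\sigma}\right)^{\frac{n-2}{n}}.
\end{equation}
For $3\leq n\leq6$ we do not have a closed form. In that case the graph of $\Lambda_n$ is the curve \eqref{eq:curve}, which is obtained by algebraic operations from the solution of
\begin{equation}\label{eq:pendulum}
  \ddot\phi+(n-2)\dot\phi=(n-1)\sin\phi\cos\phi
\end{equation}
with $\phi(t)\sim e^t$ as $t\to-\infty$.

\begin{theorem}\label{theorem:main}
For every $n\geq3$,
\[
  \sigma^*(n)^{n-1}=|\Sp^{n-1}|\max_{0\leq\sigma\leq1}\sigma^{n-2}\Lambda_n(\sigma).
\]
No domain attains $\sigma^*(n)$, and the supremum is the same over smooth domains diffeomorphic to a ball. The maximum on the right occurs at a single point $\sigma_*\in(0,1)$. If a maximizing sequence is scaled so that $|\Omega_j|=|\B|$, then $\sigma_1(\Omega_j)\to\sigma_*$ and, after translations, $|\Omega_j\triangle\B|\to0$.
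\end{theorem}

We deduce this from the solution of the problem in which both volumes are prescribed. For $I>1$ let $\Sigma_n(I)$ be the unique $\sigma\in(0,1)$ with $\Lambda_n(\sigma)=I\sigma$.

\begin{theorem}\label{theorem:both}
Let $n\geq3$ and $I>1$. Every domain $\Omega\subset\R^n$ with $|\Omega|=|\B|$ and $|\partial\Omega|=I|\partial\B|$ satisfies
\[
  \sigma_1(\Omega)<\Sigma_n(I).
\]
For every $I$ the constant is best possible, even among smooth domains diffeomorphic to a ball.
\end{theorem}

Since $\Sigma_n(I)<1$, Theorem \ref{theorem:both} contains Brock's theorem. Letting $I\to\infty$ we recover the bound of \cite{V} for $\sigma_1$ when $n\geq 7$, and we obtain the sharp constant in the remaining dimensions $3\leq n\leq6$. We also answer the question in \cite{V} of whether the ball maximizes the first weighted Neumann eigenvalue in those dimensions (Corollary \ref{corollary:neumann}).

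The nearly optimal domains are made by removing many tiny balls from a core $\B_a\subset\B$. In the limit the first eigenfunctions form a map $u:\B\to\R^{n+1}$ which is a harmonic map into $\Sp^n$ on the core, and has harmonic components on the shell $\B\setminus\B_a$. The density of boundary volume in the core is proportional to $|\nabla u|^2$. For the upper bound we use translates of conformal deformations of $u$, suitably truncated, as test functions.

In Section \ref{section:bound} we prove an upper bound associated with a general rotationally symmetric test map. In Section \ref{section:core} we construct the optimal maps and the function $\Lambda_n$. In Section \ref{section:perforated} we construct the nearly optimal domains and prove the main theorems.

\section{Upper bounds}\label{section:bound}

The finiteness of $\sigma^*(n)$ is due to Colbois, El Soufi and Girouard \cite{CEG}. The explicit bound in \cite{FS} uses a conformal map into $\Sp^n$ as a test map, and the bound in \cite{V} uses $x/|x|$ together with Weinberger's transplantation argument \cite{We}. Both maps have constant length. We use maps of length at least one, and the excess length on $\partial\Omega$ improves the estimate. As in the work of Freitas and Laugesen \cite{FL} on the Robin problem, we extend the test map exponentially outside the ball and handle the boundary term by the divergence theorem. The balancing argument combines those of Weinberger and Hersch \cite{He}.

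From now on $n\geq3$, $m=n-1$, $r=|x|$, and $dS$ denotes boundary measure. A nonzero finite measure $\mu$ on $\overline\Omega$ without atoms is called \emph{admissible} if
\begin{equation}\label{eq:admissible}
  \min_{c\in\R}\int(v-c)^2\,d\mu\leq\int_\Omega|\nabla v|^2
\end{equation}
for all Lipschitz functions $v$. For $\sigma>0$ the measure $\sigma\,dS$ is admissible exactly when $\sigma\leq\sigma_1(\Omega)$.

A \emph{profile} is a pair $(f,g)$ of Lipschitz functions on $[0,1]$ such that $f>0$ on $(0,1]$ and $\rho:=\sqrt{f^2+g^2}\geq1$. We identify it with the map
\[
  u(x)=\Big(f(r)\frac xr,\ g(r)\Big)\in\R^{n+1},\qquad
  |\nabla u|^2=f'^2+g'^2+\frac{mf^2}{r^2}.
\]
This map has finite energy because $n\geq3$. Put $z=g/\rho$, and for $-1<b<1$ let $u_b$ be the profile
\[
  f_b=\frac{\sqrt{1-b^2}}{1+bz}\,f,\qquad g_b=\frac{z+b}{1+bz}\,\rho .
\]
Thus $|u_b|=\rho$, and $u_b/\rho$ is the composition of $u/\rho$ with a conformal transformation of $\Sp^n$. Finally let
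\[
  J_\sigma(u,\Omega)=\int_\Omega|\nabla u|^2-\sigma\int_{\partial\Omega}(|u|^2-1).
\]

\begin{proposition}\label{proposition:bound}
Let $0\leq\sigma<1$, and let $u$ be a profile such that
\begin{equation}\label{eq:height}
  (1-\sigma)\rho(1)^2\leq1
\end{equation}
and
\begin{equation}\label{eq:conformal}
  \int_\B|\nabla u_b|^2\leq\int_\B|\nabla u|^2\quad\text{for all } b\in(-1,1).
\end{equation}
Let $\Omega$ be a domain with $|\Omega|=|\B|$, and let $\mu\geq\sigma\,dS$ be admissible on $\overline\Omega$. Then there is a point $p\in\R^n$ such that
\[
  \mu(\overline\Omega)+2\sigma^3\int_\Omega(|x-p|-1)_+\,dx\leq J_\sigma(u,\B).
\]
\end{proposition}

The main step is the following comparison. Given $\sigma$ and a profile $u=(f,g)$, define $\hat u=(\hat f,\hat g)$ on all of $\R^n$ by
\[
  (\hat f,\hat g)(r)=
  \begin{cases}
    \big(\max\{f(r),rf(1)\},\ g(r)\big), & r\leq1,\\
    e^{\sigma(r-1)}\big(f(1),g(1)\big), & r\geq1.
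  \end{cases}
\]
Note that $\hat\rho:=|\hat u|\geq1$.

\begin{lemma}\label{lemma:transplant}
If $0\leq\sigma<1$, the profile $u$ satisfies \eqref{eq:height}, and $|\Omega|=|\B|$, then
\[
  J_\sigma(\hat u,\Omega)+2\sigma^3\int_\Omega(r-1)_+\leq J_\sigma(u,\B).
\]
\end{lemma}

\begin{proof}
Write $f_1=f(1)$, $\rho_1=\rho(1)$ and $w_1=\rho_1^2-1$. Then \eqref{eq:height} says that $w_1\leq\sigma\rho_1^2$. An integration by parts gives
\[
  \int_0^1\Big(f'^2+\frac{mf^2}{r^2}\Big)r^m\,dr=f_1^2+\int_0^1\big((f/r)'\big)^2r^{m+2}\,dr.
\]
Replacing $f/r$ by $\max\{f/r,f_1\}$ does not increase the right side or change the boundary value. Hence $J_\sigma(\hat u,\B)\leq J_\sigma(u,\B)$.

Let
\[
  w=\min\{\hat\rho^2-1,\ rw_1\}\ \text{ for } r\leq1,\qquad w=\hat\rho^2-1\ \text{ for } r\geq1.
\]
The vector field $w\,x/r$ is locally Lipschitz, and its length is at most $\hat\rho^2-1$. By the divergence theorem,
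\begin{equation}\label{eq:calibration}
  J_\sigma(\hat u,\Omega)\leq\int_\Omega G,\qquad
  G=|\nabla\hat u|^2-\sigma\Big(w'+\frac{mw}{r}\Big),
\end{equation}
with equality when $\Omega=\B$. We compare $G$ with the constant
\[
  G_1=mf_1^2-\sigma^2\rho_1^2-\sigma mw_1 .
\]

First let $r<1$. Then $\hat f/r\geq f_1$ and $w/r\leq w_1$, so
\[
  G-G_1\geq\hat\rho'^2-\sigma w'+\sigma^2\rho_1^2 .
\]
Almost everywhere on the set $\{w=rw_1\}$ we have $w'=w_1\leq\sigma\rho_1^2$, so the right side is nonnegative. On the complement we have $\hat\rho\leq\rho_1$ and $w'=2\hat\rho\hat\rho'$, so the right side is at least $(\hat\rho'-\sigma\hat\rho)^2$. Thus $G\geq G_1$ almost everywhere in $\B$.

Now let $r>1$. Here
\[
  G=\frac{m\hat f^2}{r^2}-\sigma^2\hat\rho^2-\frac{\sigma m(\hat\rho^2-1)}{r},
\]
which tends to $G_1$ as $r\to1$. Setting $y=\sigma r$ we compute
\[
  r^3G'+2y^3\hat\rho^2=2m(y-1)\hat f^2+my\big[(1-2y)\hat\rho^2-1\big].
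\]
The function $(1-2y)e^{2y}$ decreases for $y\geq0$, so $(1-2y)\hat\rho^2\leq(1-2\sigma)\rho_1^2\leq1$. Hence the right side is nonpositive when $y\leq1$. When $y>1$ it is at most $m\hat\rho^2(3y-2-2y^2)$, which is negative. Therefore $G'\leq-2\sigma^3$, and $G\leq G_1-2\sigma^3(r-1)$ for $r>1$.

Since $|\Omega\setminus\B|=|\B\setminus\Omega|$, we conclude that
\[
  \int_\Omega G-\int_\B G=\int_{\Omega\setminus\B}(G-G_1)-\int_{\B\setminus\Omega}(G-G_1)
  \leq-2\sigma^3\int_\Omega(r-1)_+ .
\]
Together with \eqref{eq:calibration} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:bound}]
Let $\hat u_b$ be the extension of $u_b$ defined above, and consider
\[
  \Psi(p,b)=\int\hat u_b(x-p)\,d\mu(x)=(\Psi_1,\Psi_2)\in\R^n\times\R.
\]
Since $\mu$ has no atoms, $\Psi$ is continuous by dominated convergence. Choose $R$ with $\overline\Omega\subset\B_R$. If $|p|=R$, then $(x-p)\cdot p<0$ on $\overline\Omega$, so $\Psi_1\cdot p<0$. Since $|z|<1$ for $r>0$, we have $g_b\to\pm\rho$ locally uniformly on $(0,1]$ as $b\to\pm1$. Hence $\Psi_2$ extends continuously to $b=\pm1$, with $\pm\Psi_2(p,\pm1)>0$. For $b_0$ close to $1$ the field $(\Psi_1,-\Psi_2)$ therefore points inward along the boundary of $\overline\B_R\times[-b_0,b_0]$. By Brouwer's theorem $\Psi$ has a zero $(p,b)$, and we translate so that $p=0$.

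The components of $v=\hat u_b$ satisfy \eqref{eq:admissible}. Indeed, the maps $\min\{1,r/\epsilon\}\,v$ are Lipschitz on bounded sets, and they converge to $v$ in $W^{1,2}(\Omega)$ and in $L^2(\mu)$. The components have mean zero, so $\int|v|^2d\mu\leq\int_\Omega|\nabla v|^2$. Using $|v|\geq1$ and $\mu\geq\sigma\,dS$ we obtain
\begin{equation}\label{eq:test}
  \mu(\overline\Omega)=\int|v|^2d\mu-\int(|v|^2-1)\,d\mu\leq J_\sigma(v,\Omega).
\end{equation}
Since $|u_b|=|u|$, Lemma \ref{lemma:transplant} applies to $u_b$, and \eqref{eq:conformal} gives $J_\sigma(u_b,\B)\leq J_\sigma(u,\B)$. The proposition follows.
\end{proof}

When $\sigma=0$ the divergence theorem is not needed, and the proof applies to any bounded open set $\Omega$ with $|\Omega|=|\B|$.

\section{Spectrum of the ball with a weighted core}\label{section:core}

In this section we construct, for each $\sigma\in[0,1)$, a profile and a measure on $\overline\B$ which give equality in Proposition \ref{proposition:bound}. The link between optimal measures and harmonic maps into spheres in higher dimensions is due to Karpukhin and Stern \cite{KS}. Equation \eqref{eq:pendulum} describes the rotationally symmetric harmonic maps into $\Sp^n$. It was studied by J\"ager and Kaul \cite{JK}, who found the change of behavior at $n=7$.

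If $n\geq7$ we take the solution $\phi\equiv\pi/2$. If $3\leq n\leq6$ we take the solution which leaves the saddle point $(\phi,\dot\phi)=(0,0)$ with $\phi\sim\dot\phi\sim e^t$ as $t\to-\infty$. Define functions of $s\in\R$ by
\begin{gather*}
  A=\frac{m\sin\phi+\dot\phi\cos\phi}{n},\qquad B=\frac{\sin\phi-\dot\phi\cos\phi}{n},\\
  D=\frac{\dot\phi\sin\phi}{m-1},\qquad C=\cos\phi-D,\qquad T=m\sin^2\phi-\dot\phi^2,
\end{gather*}
where $\phi$ and $\dot\phi$ are evaluated at $s$. Given $s$ and $a\in(0,1]$, put $\xi=r/a$ and
\begin{equation}\label{eq:model}
  (f,g)=
  \begin{cases}
    \big(\sin\phi(s+\log\xi),\ \cos\phi(s+\log\xi)\big), & r\leq a,\\
    \big(A\xi+B\xi^{-m},\ C+D\xi^{1-m}\big), & r\geq a.
  \end{cases}
\end{equation}
The coefficients are chosen so that $f$ and $g$ are $C^1$ across $r=a$. Let $V=|\nabla u|^2$ for $r<a$ and $V=0$ for $r>a$. Then \eqref{eq:pendulum} gives $\Delta u=-Vu$, that is,
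\begin{equation}\label{eq:system}
  (r^mf')'=\Big(\frac m{r^2}-V\Big)r^mf,\qquad (r^mg')'=-Vr^mg.
\end{equation}
We want $f$ and $g$ to satisfy the same Steklov condition at $r=1$. This is automatic for $n\geq7$, since then $g\equiv0$. For $3\leq n\leq 6$ it requires $\xi=1/a$ to be a zero of
\begin{equation}\label{eq:wronskian}
  W(\xi)=\xi^m(gf_\xi-fg_\xi)=AC\xi^m+mAD\xi-mBC\xi^{-1}-BD\xi^{-m}.
\end{equation}

\begin{lemma}\label{lemma:ode}
Let $3\leq n\leq6$.
\begin{enumerate}
\item We have $0<\phi<\pi$ and $T>0$. The function $\dot\phi$ has a first zero $s_+$, and $\phi(s_+)>\pi/2$. On $(-\infty,s_+]$ we have $0\leq\dot\phi<\sin\phi$, and hence $A,B>0$.
\item The function $C$ has exactly one zero $s_-$ in $(-\infty,s_+]$, and $-1<C<0$ on $(s_-,s_+]$.
\item For $s\in(s_-,s_+]$ the function $W$ has exactly one zero $L(s)$ in $[1,\infty)$, and $C+DL^{1-m}<0$. The function $L$ is continuous, $L(s_+)=1$, and $L(s)\to\infty$ as $s\to s_-$.
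\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\dot T=2(m-1)\dot\phi^2$ and $T(-\infty)=0$. So $T>0$, and $\phi$ stays in $(0,\pi)$. As $T$ is increasing and bounded, the trajectory converges to the equilibrium $(\pi/2,0)$. The linearization there has characteristic polynomial $\lambda^2+(m-1)\lambda+m$, whose roots are not real when $2\leq m\leq5$. Hence the trajectory spirals, and $\dot\phi$ has a first zero $s_+$. There $\ddot\phi\leq0$, and the trajectory is not at an equilibrium, so $\phi(s_+)>\pi/2$.

The function $q=\dot\phi/\sin\phi$ satisfies $q^2<m$, $q(-\infty)=1$, and
\[
  \dot q=-(m-1)q+(m-q^2)\cos\phi.
\]
Thus $\dot q<0$ wherever $q\geq1$. If $q(t_0)\geq1$, then $q$ would be greater than $1$ and decreasing on $(-\infty,t_0)$, contradicting $q(-\infty)=1$. So $q<1$.

(2) From \eqref{eq:pendulum},
\[
  (m-1)\dot C=-(m\sin^2\phi+\dot\phi^2)\cos\phi.
\]
So $C$ decreases from $1$ until $\phi=\pi/2$, where $C=-\dot\phi/(m-1)\in(-1,0)$. It then increases to $C(s_+)=\cos\phi(s_+)<0$.

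(3) We have $W(1)=\dot\phi(s)\geq0$, $W_\xi=m\xi^{m-2}fg$, and $W\to-\infty$ as $\xi\to\infty$. For $\xi\geq1$ the function $f$ is positive, and $g$ is nonincreasing with limit $C<0$. Hence $W$ increases on a possibly empty initial interval, and afterwards decreases strictly. It therefore has a unique zero $L$, at which $g<0$. Since $W>0$ on $[1,L)$ and $W<0$ on $(L,\infty)$, the zero depends continuously on $s$. Clearly $L(s_+)=1$. Finally $L^{m-1}>D/|C|$, which tends to infinity as $s\to s_-$.
\end{proof}

We call the map \eqref{eq:model} a \emph{model} if $n\geq7$ and $a\in(0,1]$ is arbitrary, or if $3\leq n\leq6$, $s\in(s_-,s_+]$ and $a=1/L(s)$. To a model we associate the numbers
\begin{equation}\label{eq:curve}
  \sigma=\frac{A-mBa^n}{A+Ba^n},\qquad \Lambda=\sigma+\frac{T\,a^{n-2}}{n-2}.
\end{equation}
By construction
\begin{equation}\label{eq:steklov}
  f'(1)=\sigma f(1),\qquad g'(1)=\sigma g(1).
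\end{equation}
On the shell $a<r<1$ we have $\Delta\rho^2=2|\nabla u|^2>0$, while $\rho(a)=1$ and $\rho'(a)=0$. Hence $\rho\geq1$, and a model is a profile. If $a<1$, it also follows that $\rho(1)>1$ and $\sigma=\rho'(1)/\rho(1)>0$. If $a=1$, then $\sigma=0$. Since $A,B>0$, we always have $\sigma<1$. As $s\to s_-$ (or as $a\to0$, if $n\geq7$) we have $a\to0$ and $(\sigma,\Lambda)\to(1,1)$. By continuity, every $\sigma\in[0,1)$ comes from a model.

\begin{proposition}\label{proposition:model}
Every model $u$ satisfies \eqref{eq:height} and \eqref{eq:conformal}. The measure $\mu_u=V\,dx+\sigma\,dS$ is admissible on $\overline\B$, and
\begin{equation}\label{eq:mass}
  \mu_u(\overline\B)=J_\sigma(u,\B)=\Lambda\,|\partial\B|.
\end{equation}
\end{proposition}

\begin{proof}
Let
\[
  P(r)=r^{m-1}\big(mf^2-r^2(f'^2+g'^2)\big).
\]
Since $V(ff'+gg')=0$, the system \eqref{eq:system} gives $P'=(m-1)r^m|\nabla u|^2$. Also $P(0)=0$, so
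\begin{equation}\label{eq:pohozaev}
  |\partial\B|\,P(r)=(m-1)\int_{\B_r}|\nabla u|^2\geq0 .
\end{equation}
As $P(a)=Ta^{m-1}$, this shows that $\int_\B V=M|\partial\B|$, where $M=Ta^{m-1}/(m-1)=\Lambda-\sigma$. Integrating by parts and using \eqref{eq:steklov},
\begin{equation}\label{eq:energy}
  \int_\B|\nabla u|^2=\big(M+\sigma\rho(1)^2\big)|\partial\B|.
\end{equation}
This proves \eqref{eq:mass}.

\emph{Proof of \eqref{eq:height}.} By \eqref{eq:steklov}, \eqref{eq:pohozaev} and \eqref{eq:energy},
\[
  mf(1)^2-\sigma^2\rho(1)^2=(m-1)\big(M+\sigma\rho(1)^2\big).
\]
This can be rewritten as
\[
  (1-\sigma)(m+\sigma)\rho(1)^2=mg(1)^2+Ta^{m-1}.
\]
Now $g(1)=(1-a^{m-1})C+a^{m-1}g(a)$ and $|C|\leq1$, so by convexity
\[
  g(1)^2\leq1-a^{m-1}+a^{m-1}g(a)^2=1-a^{m-1}f(a)^2 .
\]
Since $T\leq mf(a)^2$, we get $(1-\sigma)(m+\sigma)\rho(1)^2\leq m$, which implies \eqref{eq:height}.

\emph{Proof of \eqref{eq:conformal}.} This is a weighted version of El Soufi's inequality for harmonic maps with positive stress-energy tensor \cite{E}. Write $(f,g)=\rho(\sin\theta,\cos\theta)$, so that $z=\cos\theta$, and let
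\[
  e=|\nabla(u/\rho)|^2=\theta'^2+\frac{m\sin^2\theta}{r^2}.
\]
Then $|\nabla u_b|^2=\rho'^2+(1-b^2)(1+bz)^{-2}\rho^2e$. From $\Delta u=-Vu$ we get $\Delta\rho=(e-V)\rho$, and hence
\[
  (r^m\rho^2z')'=-r^m\rho^2ez .
\]
By \eqref{eq:steklov}, $z'(1)=0$. Multiplying the equation by $2b/(1+bz)$ and integrating gives
\[
  \int_\B\rho^2e\,\frac{2bz}{1+bz}=-\int_\B\rho^2\frac{2b^2z'^2}{(1+bz)^2}.
\]
We combine this with the identity
\[
  1-\frac{1-b^2}{(1+bz)^2}=\frac{2bz}{1+bz}+\frac{b^2(1-z^2)}{(1+bz)^2}
\]
to obtain
\[
  \int_\B\big(|\nabla u|^2-|\nabla u_b|^2\big)
  =b^2\int_\B\frac{\rho^2\sin^2\theta}{(1+bz)^2}\Big(\frac{m\sin^2\theta}{r^2}-\theta'^2\Big).
\]
The integrand is nonnegative, because \eqref{eq:pohozaev} gives $\rho^2\theta'^2\leq f'^2+g'^2\leq mf^2/r^2$.

\emph{Admissibility.} Let $v$ be Lipschitz, and write $v=v_0+v_1$, where $v_0(r)$ is the mean of $v$ over $\partial\B_r$. This splitting is orthogonal for the Dirichlet integral and in $L^2(\mu_u)$, so we may treat the two parts separately. We use Jacobi's identity: if $(r^my')'=-Ur^my$, then wherever $y\neq0$,
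\begin{equation}\label{eq:jacobi}
  r^m(k'^2-Uk^2)=r^my^2\big((k/y)'\big)^2+\big(r^mk^2y'/y\big)'.
\end{equation}
Take $y=f$, and note that $f'/f=O(1/r)$ at the origin. For every Lipschitz $k$ we get
\[
  \int_0^1\Big(k'^2+\frac{mk^2}{r^2}-Vk^2\Big)r^m\,dr\geq\sigma k(1)^2.
\]
We apply this to $v_1$ along each ray. Since the first nonzero eigenvalue of $\Sp^{n-1}$ is $m$, it follows that $\int v_1^2\,d\mu_u\leq\int_\B|\nabla v_1|^2$.

It remains to find $c$ such that $k=v_0-c$ satisfies
\begin{equation}\label{eq:radial}
  \int_0^1(k'^2-Vk^2)r^m\,dr\geq\sigma k(1)^2.
\end{equation}
If $n\geq7$, take $c=v_0(1)$. Then \eqref{eq:radial} follows from Hardy's inequality, because $r^2V\leq n-1\leq(n-2)^2/4$. If $3\leq n\leq6$, then by Lemma \ref{lemma:ode} we have $g(0)=1$, $g(1)<0$, and $g'<0$ on $(0,1)$. So $g$ has a single zero $r_0$, which is simple. Take $c=v_0(r_0)$, and integrate \eqref{eq:jacobi} with $y=g$ over $(0,r_0)$ and $(r_0,1)$. The boundary terms at $0$ and $r_0$ vanish, and we obtain \eqref{eq:radial}.
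\end{proof}

\begin{proposition}\label{proposition:Lambda}
The number $\Lambda$ in \eqref{eq:curve} depends only on $\sigma$ and $n$. The resulting function $\Lambda_n$, extended by $\Lambda_n(1)=1$, is continuous, concave and strictly decreasing on $[0,1]$. For $n\geq7$ it is given by \eqref{eq:closed}.
\end{proposition}

\begin{proof}
Let $u$ and $\tilde u$ be models, with numbers $(\sigma,\Lambda)$ and $(\tau,\tilde\Lambda)$. Since $g_b\to\pm\rho$ as $b\to\pm1$, we can choose $b$ with $\int g_b\,d\mu_{\tilde u}=0$. The other components of $u_b$ have mean zero by symmetry. As in \eqref{eq:test}, and then by \eqref{eq:conformal},
\[
  \mu_{\tilde u}(\overline\B)\leq J_\tau(u_b,\B)\leq J_\tau(u,\B).
\]
By \eqref{eq:mass} this says that
\[
  \tilde\Lambda\leq\Lambda-(\tau-\sigma)\big(\rho(1)^2-1\big).
\]
If $\tau=\sigma$, exchanging the two models shows that $\tilde\Lambda=\Lambda$. In general the inequality provides a supporting line above the graph at each $\sigma\in[0,1)$. Its slope is negative when $\sigma>0$ and zero when $\sigma=0$. So $\Lambda_n$ is concave and strictly decreasing on $[0,1)$, and hence continuous there. We have already seen that its limit at $1$ is $1$.

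For $n\geq7$ we have $A=m/n$, $B=1/n$ and $T=m$. Then \eqref{eq:curve} gives $a^n=m(1-\sigma)/(m+\sigma)$, and \eqref{eq:closed} follows.
\end{proof}

\section{Perforated balls in dimension at least 3}\label{section:perforated}

We now show that the measures $\mu_u$ can be realized in the limit by the boundary measures of smooth domains.

\begin{proposition}\label{proposition:approximation}
For each $\sigma\in(0,1)$ there are smooth domains $\Omega_j\subset\R^n$, diffeomorphic to a ball, such that
\[
  |\Omega_j|\to|\B|,\qquad \sigma|\partial\Omega_j|\to\Lambda_n(\sigma)|\partial\B|,\qquad
  \liminf_{j\to\infty}\sigma_1(\Omega_j)\geq\sigma .
\]
\end{proposition}

The first step is homogenization by perforation. This method was introduced for the Steklov problem by Girouard, Henrot and Lagac\'e \cite{GHL}, and variable densities appear in \cite{GL,GKL}. We include a proof of the version we need.

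\begin{lemma}\label{lemma:holes}
Let $\beta\geq0$ be a bounded measurable function with compact support in $\B$, and let $\nu=\beta\,dx+dS$. Suppose that $\sigma>0$ and that $\sigma\nu$ is admissible on $\overline\B$. Then there are domains $\Omega^\epsilon$, each obtained from $\B$ by removing finitely many disjoint closed balls contained in $\B$, such that
\[
  |\partial\Omega^\epsilon|=\nu(\overline\B),\qquad \lim_{\epsilon\to0}|\Omega^\epsilon|=|\B|,\qquad
  \liminf_{\epsilon\to0}\sigma_1(\Omega^\epsilon)\geq\sigma .
\]
\end{lemma}

\begin{proof}
In this proof $K$ denotes constants independent of $\epsilon$. Consider the cubes $Q$ of the lattice $\epsilon\mathbb Z^n$ with $\int_Q\beta>0$. For small $\epsilon$ they lie in $\B$. Remove from each one the concentric closed ball $H_Q$ with $|\partial H_Q|=\int_Q\beta$, and call the resulting domain $\Omega^\epsilon$. The radii satisfy $r_Q\leq K\epsilon^{n/m}=o(\epsilon)$. This gives the first two assertions.

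Suppose that $\sigma_1(\Omega^\epsilon)\to\ell<\infty$ along a sequence, and let $v_\epsilon$ be first eigenfunctions with $\int_{\partial\Omega^\epsilon}v_\epsilon^2=1$. Extend $v_\epsilon$ across each hole so that its Dirichlet integral on $H_Q$ is at most $K$ times that on the surrounding annulus of radii $r_Q$ and $2r_Q$. This is possible because the estimate is scale invariant. The extensions are bounded in $W^{1,2}(\B)$. A subsequence therefore converges to some $v$, weakly in $W^{1,2}(\B)$ and strongly in $L^2(\B)$ and $L^2(\partial\B)$. The total volume of the holes tends to zero, so $\mathbf 1_{\Omega^\epsilon}\nabla v_\epsilon$ converges weakly to $\nabla v$. Hence $\int_\B|\nabla v|^2\leq\ell$.

Let $v_Q$ be the mean of $v_\epsilon$ over $Q$, and let $\psi=v_\epsilon-v_Q$. By the trace inequality on $H_Q$, H\"older's inequality, and the Sobolev--Poincar\'e inequality on $Q$,
\begin{align*}
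  \int_{\partial H_Q}\psi^2
  &\leq Kr_Q\int_{H_Q}|\nabla\psi|^2+\frac K{r_Q}\int_{H_Q}\psi^2\\
  &\leq Kr_Q\Big(\int_Q|\nabla\psi|^2+\|\psi\|^2_{L^{2n/(n-2)}(Q)}\Big)
  \leq Kr_Q\int_Q|\nabla v_\epsilon|^2 .
\end{align*}
The sum over $Q$ tends to zero. By the Poincar\'e inequality we also have $\sum_Q\int_Q(v_\epsilon-v_Q)^2\leq K\epsilon^2$. It follows that for $k=1,2$,
\[
  \sum_Q\int_{\partial H_Q}v_\epsilon^k=\sum_Qv_Q^k\int_Q\beta+o(1)\longrightarrow\int_\B\beta v^k .
\]
Thus $\int v\,d\nu=0$ and $\int v^2d\nu=1$. Since $\beta$ is bounded, \eqref{eq:admissible} for $\sigma\nu$ extends by density to $W^{1,2}(\B)$. Therefore $\sigma\leq\int_\B|\nabla v|^2\leq\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:approximation}]
Take a model with parameter $\sigma$. Then $a<1$. Apply Lemma \ref{lemma:holes} with $\beta=\sigma^{-1}\min\{V,N\}$, noting that $\sigma\nu\leq\mu_u$ is admissible. As $N\to\infty$ we have $\sigma\nu(\overline\B)\to\Lambda_n(\sigma)|\partial\B|$. A diagonal sequence of perforated balls has the required limits.

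To change the topology we use the following result of Fraser and Schoen \cite[Proposition 4.1 and the proof of Theorem 1.2]{FS}; see also \cite{Ho}. Let $\Omega$ be a smooth domain of dimension at least $3$. Take finitely many disjoint embedded arcs in $\overline\Omega$ which meet $\partial\Omega$ only at their endpoints, and do so orthogonally. Then removing sufficiently thin tubes about the arcs, and rounding the corners, changes $|\Omega|$, $|\partial\Omega|$ and $\sigma_1(\Omega)$ by arbitrarily small amounts.

Since $n\geq3$, we can join each hole of a perforated ball to $\partial\B$ by its own arc, with the arcs disjoint. A hole together with its tube is a regular neighborhood of an arc with one end on $\partial\B$, so it can be pushed out of $\B$ by an isotopy. The resulting domain is therefore diffeomorphic to a ball.
\end{proof}

For $I>1$ recall that $\Sigma_n(I)$ is defined by $\Lambda_n(\sigma)=I\sigma$. By Proposition \ref{proposition:Lambda}, $\Sigma_n$ is a decreasing homeomorphism from $(1,\infty)$ onto $(0,1)$.

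\begin{customthm}{\ref{theorem:both}}
If $|\Omega|=|\B|$ and $|\partial\Omega|=I|\partial\B|$ with $I>1$, then $\sigma_1(\Omega)<\Sigma_n(I)$. The constant is best possible among smooth domains diffeomorphic to a ball.
\end{customthm}

\begin{proof}
Let $|\Omega|=|\B|$, and let $\sigma\in(0,1)$ satisfy $\sigma\leq\sigma_1(\Omega)$. Propositions \ref{proposition:bound} and \ref{proposition:model}, applied to $\mu=\sigma\,dS$, give a point $p$ with
\begin{equation}\label{eq:quantitative}
  \sigma|\partial\Omega|+2\sigma^3\int_\Omega(|x-p|-1)_+\,dx\leq\Lambda_n(\sigma)|\partial\B|.
\end{equation}
If $\sigma_1(\Omega)\geq\Sigma_n(I)$, we may take $\sigma=\Sigma_n(I)$, and then the integral must vanish. So $\Omega$ is a Lipschitz domain of full measure in a unit ball. It is therefore that ball, contradicting $I>1$.

For sharpness, apply Proposition \ref{proposition:approximation} with $\sigma=\Sigma_n(I')$, where $I'<I$ tends to $I$, and rescale. This gives smooth domains $\Omega_j$, diffeomorphic to a ball, with $|\Omega_j|=|\B|$ and $\liminf\sigma_1(\Omega_j)\geq\Sigma_n(I)$, whose boundary volumes tend to $I|\partial\B|$ from below.

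It remains to correct the boundary volume. Let $\eta$ be the unit normal of $\partial\Omega_j$, and number the axes so that the mean of $\eta_1^2$ is at least $1/n$. The map $E_t=\operatorname{diag}(e^t,e^{-t},1,\dots,1)$ preserves volume, and $|\partial(E_t\Omega_j)|=\int_{\partial\Omega_j}|E_{-t}\eta|$. Since
\[
  |E_t\eta|+|E_{-t}\eta|\geq\eta\cdot(E_t+E_{-t})\eta\geq2+t^2\eta_1^2,
\]
one of the domains $E_{\pm t}\Omega_j$ has boundary volume at least $(1+\frac{t^2}{2n})|\partial\Omega_j|$. Hence there are $t_j\to0$ with $|\partial(E_{t_j}\Omega_j)|=I|\partial\B|$. The variational characterization gives $\sigma_1(E_t\Omega_j)\geq e^{-3|t|}\sigma_1(\Omega_j)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $F(\sigma)=\sigma^{n-2}\Lambda_n(\sigma)$, so that $F(0)=0$ and $F(1)=1$. Along the models with $a\to0$, the quantities $A$, $B$ and $T$ have positive limits. So \eqref{eq:curve} gives $1-\sigma=O(a^n)$ and $\Lambda-\sigma\geq ca^{n-2}$ with $c>0$. Hence $\max F>1$. Since $\log F$ is strictly concave on $(0,1]$, the maximum occurs at a single point $\sigma_*\in(0,1)$.

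Scale $\Omega$ so that $|\Omega|=|\B|$. If $\Omega$ is a ball, then $\sigma_1(\Omega)^{n-1}|\partial\Omega|=|\partial\B|<F(\sigma_*)|\partial\B|$. Otherwise $|\partial\Omega|>|\partial\B|$, so $\sigma=\sigma_1(\Omega)<1$ by Theorem \ref{theorem:both}. Multiplying \eqref{eq:quantitative} by $\sigma^{n-2}$ we get
\begin{equation}\label{eq:final}
  \sigma^{n-1}|\partial\Omega|+2\sigma^{n+1}\int_\Omega(|x-p|-1)_+\,dx
  \leq F(\sigma)|\partial\B|\leq F(\sigma_*)|\partial\B|,
\end{equation}
and the integral is positive. Thus every domain satisfies
\[
  \sigma_1(\Omega)^{n-1}|\partial\Omega|<F(\sigma_*)|\partial\B| .
\]
Proposition \ref{proposition:approximation} with $\sigma=\sigma_*$ shows that this bound is approached by smooth domains diffeomorphic to a ball.

Along a maximizing sequence, \eqref{eq:final} forces $F(\sigma_1(\Omega_j))\to F(\sigma_*)$, and so $\sigma_1(\Omega_j)\to\sigma_*$. It then forces the integral to tend to zero. After translating so that $p=0$, we have for every $\delta>0$
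\[
  \tfrac12|\Omega_j\triangle\B|=|\Omega_j\setminus\B|
  \leq|\B_{1+\delta}\setminus\B|+\frac1\delta\int_{\Omega_j}(r-1)_+ .
\]
Therefore $|\Omega_j\triangle\B|\to0$.
\end{proof}

We finish with the endpoint $\sigma=0$. By \eqref{eq:curve},
\[
  \Lambda_n(0)=\frac{n-1}{n-2}\sin^2\phi(s_+)\quad\text{for }3\leq n\leq6,\qquad
  \Lambda_n(0)=\frac{n-1}{n-2}\quad\text{for }n\geq7 .
\]
For a nonzero finite measure $\mu$ on $\overline\Omega$ without atoms, the first weighted Neumann eigenvalue $\lambda_1(\Omega,\mu)$ is the largest $\lambda\geq0$ such that $\lambda\mu$ satisfies \eqref{eq:admissible}. The following result is due to Vinokurov \cite{V} when $n\geq7$. For $3\leq n\leq6$ its first part answers the question raised there.

\begin{corollary}\label{corollary:neumann}
Let $n\geq3$. For every bounded open set $\Omega\subset\R^n$ with $|\Omega|=|\B|$ and every such $\mu$,
\[
  \lambda_1(\Omega,\mu)\,\mu(\overline\Omega)\leq\Lambda_n(0)|\partial\B|.
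\]
Equality holds for $\Omega=\B$ and $\mu=|\nabla u|^2dx$, where $u$ is the model with $a=1$. Moreover, over all domains in $\R^n$,
\[
  \sup_\Omega\ \sigma_1(\Omega)|\partial\Omega||\Omega|^{\frac{2-n}{n}}=n|\B|^{\frac2n}\Lambda_n(0),
\]
and this supremum is not attained.
\end{corollary}

\begin{proof}
We may assume that $\lambda_1(\Omega,\mu)>0$. The inequality is Proposition \ref{proposition:bound} with $\sigma=0$, applied to the measure $\lambda_1(\Omega,\mu)\mu$. The case of equality follows from Proposition \ref{proposition:model}.

For the last statement we scale so that $|\Omega|=|\B|$. By Theorem \ref{theorem:both}, the supremum of $\sigma_1(\Omega)|\partial\Omega|/|\partial\B|$ for a given $I>1$ is $I\Sigma_n(I)=\Lambda_n(\Sigma_n(I))$. This increases strictly from $1$, the value for the ball, to $\Lambda_n(0)$ as $I$ goes from $1$ to $\infty$. Since $|\partial\B|=n|\B|$, the result follows.
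\end{proof}

\end{document}
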